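\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\YES}{\textbf{YES}}
\newcommand{\NO}{\textbf{NO}}
\newcommand{\HMP}{\textbf{HMP}}

\title{Approximating MAX-CUT in Linear Time Requires Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Streaming algorithms are known to need linear space to approximate MAX-CUT and other constraint satisfaction problems. We prove linear space lower bounds without the streaming restriction. They hold for all randomized linear-time algorithms with adaptive random access to both the edge list and the adjacency lists of the input.

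We show that such an algorithm needs $\Omega(n)$ bits of memory to approximate MAX-CUT within $17/16-\eps$, MAX-3LIN within $2-\eps$, MAX-3SAT within $8/7-\eps$, or Label Cover within any constant. The factors for MAX-3LIN and MAX-3SAT are optimal. The bounds are unconditional, apply to non-uniform algorithms, and hold on instances of bounded degree.

The main step shows that a string made of many pieces, each with bounded independence, becomes pseudorandom for linear-length branching programs once its symbols are shifted by randomly assigned shared masks. The proof uses a hybrid argument chosen separately for each trace of the program. To handle adaptivity, it approximates the set of locations that the computation leaves unread by a low-degree polynomial in the sets read by short parts of the computation.
\end{abstract}

\section{Introduction}

The MAX-CUT value of a graph is the largest number of edges that cross a bipartition of its vertices. We ask how much memory is needed to estimate this value, and more generally the optimum of a constraint satisfaction problem (CSP). An $\alpha$-approximation algorithm must output, with probability at least $2/3$, a number between $\mathrm{OPT}/\alpha$ and $\mathrm{OPT}$.

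Kapralov and Krachun~\cite{KK19}, improving on~\cite{KKS15}, proved that a single-pass streaming algorithm needs $\Omega(n)$ bits to approximate MAX-CUT within $2-\eps$. Their theorem has been extended to general CSPs~\cite{CGSVV22,STV26} and to several passes~\cite{FMW25,FMW26}. In all these results the algorithm has no say in the order in which it sees the input. This matters. With access to adjacency lists, the hard instances of~\cite{KK19} are solved in $\widetilde O(\sqrt n)$ time and space by the bipartiteness tester of Goldreich and Ron~\cite{GR99}.

It is therefore natural to ask whether approximation needs linear memory in \emph{every} linear-time algorithm. We show that it does. Our algorithms have a read-only input. In one \emph{probe} they may read any constraint of their choice, or all constraints that contain a variable of their choice. We charge only for probes and for the memory kept between them. This is the general branching program model, defined in Section~\ref{sec:problem}, and it includes the randomized word RAM.

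\begin{theorem}\label{thm:cut}
For every $\eps\in(0,1/16)$ there is a $\Delta$ such that for every $k\ge1$ there is a $\delta>0$ for which the following holds for all large $n$. Every randomized algorithm that makes at most $kn$ probes and gives a $(17/16-\eps)$-approximation to MAX-CUT on simple graphs with at most $n$ vertices and maximum degree at most $\Delta$ uses at least $\delta n$ bits of space.
\end{theorem}

We derive this from a lower bound for Label Cover, the usual starting point for hardness of approximation. An instance of \emph{affine Label Cover} is a bipartite multigraph whose left and right vertices take labels in $\F_2^{a_1}$ and $\F_2^{a_2}$, respectively. Each edge requires the right label to be a given affine function of the left label. The \emph{value} of a CSP instance is the largest fraction of its constraints that can be satisfied together. Its \emph{degree} is the largest number of constraints containing one variable.

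\begin{theorem}\label{thm:csp}
Fix $\eps\in(0,1/8)$. There are a degree bound and label sizes, depending only on $\eps$, such that for every $k\ge1$ each of the following tasks requires space $\Omega_{\eps,k}(n)$ for randomized algorithms that make at most $kn$ probes on instances with at most $n$ variables:
\begin{enumerate}
\item distinguishing value $1$ from value at most $\eps$ in affine Label Cover;
\item distinguishing value $1$ from value at most $1/2+\eps$ in MAX-3LIN over $\F_2$;
\item distinguishing value $1$ from value at most $7/8+\eps$ in MAX-3SAT.
\end{enumerate}
\end{theorem}

Here every equation and clause has exactly three distinct variables, so a random assignment shows that $1/2$ and $7/8$ are best possible. Thus, for these two problems, linear time and sublinear space give no better ratio than ignoring the input. The space bounds are tight in our model up to a logarithmic factor, since $O(n\log n)$ bits store the whole instance. The theorems cover, for example, any constant number of passes over a vertex-arrival stream, even if the algorithm chooses a new order adaptively in every pass.

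The results have two limitations. We do not claim that $17/16$ is the optimal factor for MAX-CUT in this model. Also, $1/\delta$ is an iterated exponential in $k$. So space $o(n)$ forces time $\omega(n)$, but the time bound is only slightly superlinear.

The main difficulty is specific to gap problems. The standard method for general branching programs fixes almost all of the input and studies two small sets of positions that are read at different times. In a gap problem the fixed part already determines the answer. We instead move between the satisfiable and the random distribution in many small steps, each of which is exponentially hard to detect. The choice of steps depends on how the computation distributes its probes.

\medskip\noindent{\bf Related work:}
The closest streaming result is due to Fei, Minzer and Wang~\cite{FMW26}. They prove an $\Omega(n/p)$ space bound for MAX-3LIN, and for all predicates supporting pairwise independence, when the algorithm makes $p$ passes in one fixed order. Their dependence on $p$ is far better than our dependence on $k$, but their communication game gives each constraint to a single player and does not model random access. Bogdanov, Obata and Trevisan~\cite{BOT02} proved linear \emph{query} lower bounds for such problems. These do not constrain an algorithm that can read the whole input. Garg, Kothari and Raz~\cite{GKR20} study planted CSPs when each sample is seen once.

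Time-space tradeoffs for decision problems on general branching programs were proved by Beame, Jayram and Saks~\cite{BJS01}, Ajtai~\cite{Ajt02,Ajt05}, and Beame, Saks, Sun and Vee~\cite{BSSV03}, building on~\cite{BRS93}. They concern problems such as element distinctness and quadratic forms. Generators fooling \emph{oblivious} programs of linear length appear in~\cite{BPW12,GV17}. To our knowledge, no superlinear time bound on general branching programs was previously known for a constant-factor approximation of a CSP.

The factors in our theorems are those of H{\aa}stad's NP-hardness results~\cite{Has01}. The recent proof of NP-hardness at the Goemans--Williamson ratio~\cite{OAI26} enlarges the instance polynomially, so it does not transfer a bound of our kind.

We borrow several tools. Cutting a computation into blocks, and classifying input positions by the blocks that read them, comes from~\cite{BRS93,BJS01,Ajt02}. Our second moment estimate is in the spirit of the hidden matching analyses of~\cite{GKKRW07,KK19}. The locally uniform distribution in our reduction adapts constructions from~\cite{BOT02,Tul09}. The approximation of OR by Chebyshev polynomials is from~\cite{LN90,NS94}. The reductions from Label Cover are the Hadamard code form of H{\aa}stad's test~\cite{Has01,Kho01} and the gadget reduction of Trevisan, Sorkin, Sudan and Williamson~\cite{TSSW00}.

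\paragraph{Organization}
Section~\ref{sec:problem} defines the Hidden Mask Problem, states our lower bound for it (Theorem~\ref{thm:hmp}), and deduces the two theorems above. Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:setup} sets up the hybrids and traces. Section~\ref{sec:overview} is an informal overview. Section~\ref{sec:main} proves Theorem~\ref{thm:hmp} from one lemma, which is proved in Section~\ref{sec:key}. Two standard constructions are deferred to the appendix.

\section{Distinguishing problem and hard distribution}\label{sec:problem}

A deterministic algorithm with time $T$ and space $S$ is a \emph{branching program}: a directed graph with at most $2^S$ nodes and a start node. Each sink carries an output. Every other node carries a probe and has an outgoing arc for each possible answer. On every input a sink is reached within $T$ probes. A randomized algorithm is a distribution over such programs. The program may depend on the numbers of variables and constraints.

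For a CSP, a \emph{constraint probe} $i$ returns the $i$th constraint in the input list. A \emph{variable probe} $v$ returns all constraints containing $v$, with their positions in the list. A RAM that runs in time $T$ with $S$ bits of writable memory gives such a program with space $O(S+\log T)$ for each fixing of its random bits.

\paragraph{The Hidden Mask Problem (\HMP).}
Fix positive integers $a,d,\kappa,L$ and a real $\gamma\in(0,1]$. Let $\Sigma=\F_2^a$, let $h$ be a large multiple of $d$, and put
\[
m=Lh,\qquad \nu=m/d.
\]
Let $\mu$ be a \emph{$\gamma h$-wise uniform} distribution on $\Sigma^h$, meaning that its marginal on any set of at most $\gamma h$ coordinates is uniform. The elements of $[m]$ are called \emph{words}. They are divided into $L$ consecutive \emph{copies} of $h$ words each.

An input is a sequence $y=(p_e,s_e)_{e\in[m]}$. Here $s_e\in\Sigma$ is the \emph{symbol} of word $e$, and $p_e=(v_e,j_e)\in[\nu]\times[\kappa]$ is its \emph{slot}. We call $v_e$ the \emph{name} of $e$. In both of the following distributions the slots are independent and uniform.
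\begin{description}
\item[YES] Choose uniform \emph{masks} $x\in\Sigma^\nu$ and, independently, $z\in\Sigma^m$ from $\mu^{\otimes L}$. Set $s_e=z_e+x_{v_e}$.
\item[NO] Choose the symbols independently and uniformly.
\end{description}
There are two kinds of probes. A \emph{word probe} $e$ returns $(p_e,s_e)$. A \emph{slot probe} $p$ returns the \emph{owner} $\min\{e:p_e=p\}$ of the slot, where $\min\emptyset=\infty$. A probe \emph{touches} $e$ if it is the word probe $e$ or a slot probe with answer $e$. Each probe touches at most one word.

\begin{theorem}\label{thm:hmp}
For all $a,d,\kappa,\gamma$ and $k\ge1$ there are an integer $L$ and a $\delta>0$ such that the following holds for all large $h$ and all $\gamma h$-wise uniform $\mu$. For every branching program with time at most $k\nu$ and space at most $\delta\nu$, the acceptance probabilities under \YES\ and \NO\ differ by at most $2^{-\delta\nu}$.
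\end{theorem}

Among the parameters of the problem, only $L$ depends on $k$. The gap, degree and label sizes in the next reduction do not depend on $L$.

\paragraph{Reduction from \HMP\ to Label Cover.}
Given $\eps\in(0,1)$, let $d=\lceil16/\eps\rceil$ and $\kappa=\lceil200d/\eps\rceil$. Let $q\ge\max\{d,2^{8/\eps}\}$ be a power of two, and fix distinct $\zeta_1,\dots,\zeta_d\in\F_q$. We take $\Sigma=\F_q^d$, viewed as a vector space over $\F_2$. The distribution $\mu$ comes from the following lemma, proved in Appendix~\ref{app:code}.

\begin{lemma}\label{lem:code}
There is a $\gamma=\gamma(d)>0$ such that for every multiple $h$ of $d$ there is an array $H:[h]\times[d]\to[h/d]$ with the following properties. Each value occurs in $H$ at most $8d^3$ times. If $u\in\F_q^{h/d}$ and $\theta,\theta'\in\F_q^h$ are uniform and independent, then the vector $z\in(\F_q^d)^h$ given by
\[
z_{e,i}=u_{H(e,i)}+\theta_e+\theta'_e\zeta_i
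\]
is $\gamma h$-wise uniform.
\end{lemma}

Using a disjoint set of $h/d$ values for each copy, extend $H$ to an array $[m]\times[d]\to[\nu]$. From an input $y$ we build a Label Cover instance $\Phi(y)$. It has $\nu$ right vertices, each with a label $U\in\F_q$. It has a left vertex for each name and a \emph{spare} left vertex for each word. A left label consists of a vector $X\in\F_q^d$ and pairs $(\Theta_j,\Theta_j')\in\F_q^2$ for $j\in[\kappa]$.

There is one edge for each $(e,i)\in[m]\times[d]$. Its right endpoint is $H(e,i)$. Its left endpoint is $v_e$ if $e$ owns its slot, and the spare vertex of $e$ otherwise. Its constraint is
\begin{equation}\label{eq:lc}
U=X_i+\Theta_{j_e}+\Theta'_{j_e}\zeta_i+s_{e,i}.
\end{equation}
This is affine over $\F_2$. The instance has $2\nu+m$ vertices, $dm$ edges, and degree at most $\max\{\kappa d,8d^3\}$.

\begin{lemma}\label{lem:gap}
In the \YES\ case $\Phi(y)$ has value $1$. In the \NO\ case, for large $m$, it has value at most $\eps$ with probability at least $0.98$.
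\end{lemma}
\begin{proof}
In the \YES\ case label the right vertices by $u$. At the left endpoint used by word $e$, set $X=x_{v_e}$ and $(\Theta_{j_e},\Theta'_{j_e})=(\theta_e,\theta'_e)$. These choices do not conflict, since a slot has at most one owner. They satisfy~\eqref{eq:lc} because the characteristic is two.

In the \NO\ case a given word fails to own its slot with probability at most $m/(\kappa\nu)\le\eps/200$. By Markov's inequality, with probability at least $0.99$ the non-owners account for at most $\eps dm/2$ edges.

Now fix the slots and consider the edges of the owners. Their constraints involve at most $d\nu+2m+\nu\le4m$ field elements of the labeling. For a fixed choice of these elements, the constraints hold independently, each with probability $1/q$. The probability that some labeling satisfies at least $\eps dm/2$ of them is thus at most
\[
q^{4m}\,2^{dm}\,q^{-\eps dm/2}\le 2^{dm}q^{-\eps dm/4}\le2^{-dm}.\qedhere
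\]
\end{proof}

Call a reduction \emph{local} if it enlarges the instance by at most a constant factor, the numbers of output variables and constraints depend only on the size parameters of the input, and every probe to the output can be answered with a constant number of probes to the input.

The map $\Phi$ is local, with constants depending only on $\eps$. Edge $(e,i)$ is found by probing the word $e$ and then the slot $p_e$. The possible edges at a right vertex or a spare vertex lie at a bounded number of known positions. The edges at a name $v$ are found by probing its $\kappa$ slots and then their owners.

The remaining reductions are standard. We prove them in Appendix~\ref{app:red} in order to verify locality.

\begin{lemma}\label{lem:red}
For fixed degree and label sizes, affine Label Cover has local reductions to bounded-degree instances of MAX-3LIN, MAX-3SAT and MAX-CUT on simple graphs, with the following guarantees. The number $M>0$ depends only on the size parameters.
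\begin{center}
\begin{tabular}{c|ccc}
Label Cover value & 3LIN value & 3SAT value & MAX-CUT value\\ \hline
$1$ & $1$ & $1$ & $17M$\\
$\le\eps$ & $\le(1+\sqrt\eps)/2$ & $\le(7+\sqrt\eps)/8$ & $\le(16+\sqrt\eps)M$
\end{tabular}
\end{center}
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:cut} and~\ref{thm:csp}]
Apply $\Phi$ with parameter $\eps^2$, followed where needed by Lemma~\ref{lem:red}. For some $C=C(\eps)$ the resulting instance has at most $C\nu$ variables and degree at most $C$, and each probe to it costs at most $C$ probes to $y$. Take $L$ and $\delta_1$ from Theorem~\ref{thm:hmp} with $2C^2k$ in place of $k$. For large $n$, let $\nu$ be the largest multiple of $L$ with $C\nu\le n$, and let $h=d\nu/L$. Then $n\le2C\nu$.

An algorithm for any of the four problems with $kn$ probes and space $S$ now gives a randomized program for \HMP\ with time $2C^2k\nu$ and space $S+O_\eps(\log n)$. For MAX-CUT we accept when the estimate exceeds $(16+\eps)M$, which works because $17/(16+\eps)>17/16-\eps$. By Lemma~\ref{lem:gap}, the two acceptance probabilities differ by at least $1/3-0.02$. Some fixing of the randomness does as well. Theorem~\ref{thm:hmp} therefore gives $S\ge\delta_1n/(2C)-O_\eps(\log n)$.
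\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Fourier analysis and decision trees}

The characters of $\Sigma^m$ are the functions $s\mapsto(-1)^{\ip Zs}$ for $Z\in\Sigma^m$. The \emph{support} of $Z$ is $\{e:Z_e\neq0\}$, and $|Z|$ is its size. The density of $\mu$ with respect to the uniform distribution is $\sum_Z\widehat\mu(Z)(-1)^{\ip Zz}$, where $\widehat\mu(Z)=\E_{z\sim\mu}(-1)^{\ip Zz}$. We have
\begin{equation}\label{eq:mu}
\widehat\mu(0)=1,\qquad|\widehat\mu(Z)|\le1,\qquad\widehat\mu(Z)=0\ \text{ if }0<|Z|\le\gamma h.
\end{equation}

\begin{definition}
A function $g(y)$ has \emph{depth} at most $j$ if, for every fixing of all the slots, it is computed by a decision tree that looks at no more than $j$ symbols.
\end{definition}

The dependence on the slots is unrestricted. The depth of a product is at most the sum of the depths, and anything determined by a run of $j$ probes has depth at most $j$. A decision tree of depth $j$ is a linear combination of indicators of its leaves, each depending on at most $j$ symbols. It is therefore orthogonal to every character with $|Z|>j$.

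\subsection{Repeated values}

An entry of a sequence is \emph{unique} if its value occurs nowhere else in the sequence.

\begin{lemma}\label{lem:repeat}
Among $w\le N$ independent uniform elements of $[N]$, the probability that at least $i$ are not unique is at most $2^w(w/N)^{i/2}$. In particular, the probability that none is unique is at most $(4w/N)^{w/2}$.
\end{lemma}
\begin{proof}
If $i$ entries are not unique, then at least $\lceil i/2\rceil$ entries repeat an earlier value. There are at most $2^w$ choices for their positions. Given the past, each entry is a repeat with probability at most $w/N$.
\end{proof}

\subsection{Approximating OR}

\begin{lemma}[\cite{LN90,NS94}]\label{lem:or}
For integers $r\ge2$ and $r_0\ge1$ there is a multilinear polynomial $Q(\omega)=\sum_{|J|\le r_0}Q_J\prod_{j\in J}\omega_j$ on $\{0,1\}^r$ with $Q(0)=1$ and $|Q(\omega)|\le r/r_0^2$ for all $\omega\ne0$.
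\end{lemma}
\begin{proof}
The Chebyshev polynomial $T$ of degree $r_0$ satisfies $|T|\le1$ on $[-1,1]$ and $T(1+u)\ge1+r_0^2u$ for $u\ge0$. Take the multilinear form of
$T\bigl(\frac{r-\sum_j\omega_j}{r-1}\bigr)\big/T\bigl(\frac r{r-1}\bigr)$.
\end{proof}

\section{The basic setup: hybrids, masks and traces}\label{sec:setup}

From now on $a,d,\kappa,\gamma,k$ are as in Theorem~\ref{thm:hmp}. Put
\[
K=2^{1+a/\gamma},\qquad\lambda=\tfrac14(4K)^{-4}.
\]
The integers $r$ and $L$ will be chosen in Section~\ref{sec:key}. We take $h$ large in terms of all these constants; in particular, $\gamma h\ge L$ and $k\nu\ge r$. All expectations below are over uniform and independent $x$ and $y$, or over the indicated parts of them. For a set $B$ of words, $y_B$ denotes their slots and symbols, and $y_{-B}$ denotes the rest of the input.

\subsection{The hybrid distributions}

For $Z\in\Sigma^m$ let
\[
\chi_Z(x,y)=(-1)^{\sum_e\ip{Z_e}{s_e+x_{v_e}}}.
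\]
For $I\subseteq[L]$, consider the distribution in which the copies in $I$ are generated as in the \YES\ case and the others as in the \NO\ case. The joint density of $(x,y)$ under this distribution is
\begin{equation}\label{eq:density}
D_I=\prod_{c\in I}\ \sum_{Z\text{ supported in copy }c}\widehat\mu(Z)\chi_Z=\sum_U\widehat D_I(U)\chi_U.
\end{equation}
Thus $D_I\ge0$ and $\E D_I=1$, and $D_I$ depends only on $x$ and the copies in $I$. Write $P_I(f)=\E[fD_I]$. Then $P_{[L]}(f)$ and $P_\emptyset(f)$ are the expectations of $f$ under \YES\ and \NO.

\begin{lemma}\label{lem:count}
For every $w\ge0$ we have $\sum_{|U|=w}|\widehat D_I(U)|\le K^w$. The sum is zero if $0<w\le\gamma h$.
\end{lemma}
\begin{proof}
The case $w=0$ is clear. By~\eqref{eq:mu}, all coefficients are at most $1$ in absolute value, and a $U$ with nonzero coefficient has more than $\gamma h$ nonzero entries in each copy that it meets. So if $|U|=w>0$, then $w>\gamma h\ge L$ and $U$ meets at most $w/(\gamma h)$ copies. There are at most $2^L2^{aw/\gamma}\le K^w$ such $U$.
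\end{proof}

\begin{lemma}[Few planted copies]\label{lem:few}
If $|I|h\le\lambda\nu$, then $|P_I(f)-P_\emptyset(f)|\le2^{-\gamma h}$ for every function $f(y)$ with $|f|\le1$.
\end{lemma}
\begin{proof}
If one of the names on the support of $U$ is unique among those names, then $\E_x\chi_U=0$. Lemmas~\ref{lem:repeat} and~\ref{lem:count} therefore bound the difference by
\[
\sum_{\gamma h<w\le\lambda\nu}K^w(4w/\nu)^{w/2}\le\sum_{w>\gamma h}(2K\sqrt\lambda)^w\le\sum_{w>\gamma h}4^{-w}\le2^{-\gamma h}.\qedhere
\]
\end{proof}

\subsection{Functions of small depth cannot predict the masks}

The next lemma is our source of cancellation. The gain per word in it can be made as large as we like by making $\ell/\nu$ small.

\begin{lemma}[Masking lemma]\label{lem:mask}
Let $B$ be a set of $\ell$ words outside the copies in $I$, with $1\le\ell\le\lambda\nu$, and let $Z$ have support $B$. If $|g|\le1$ and $g$ has depth at most $\lambda\nu$, then
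\[
\E_{x,y_{-B}}\Bigl[D_I\,\bigl|\E_{y_B}[g\chi_Z]\bigr|\Bigr]\le(2\ell/\nu)^{\ell/4}.
\]
\end{lemma}
\begin{proof}
Let $y'$ be obtained from $y$ by resampling $y_B$. Since $D_I$ is a density that does not depend on $y_B$, Cauchy--Schwarz bounds the square of the left side by
\[
\sum_U\widehat D_I(U)\,\E\bigl[g(y)g(y')\,\chi_U(x,y)\chi_Z(x,y)\chi_Z(x,y')\bigr].
\]
Consider one term, put $w=|U|+2\ell$, and fix all slots of $y$ and $y'$. The expectation then splits into an average over the symbols and an average over $x$. Each is at most $1$ in absolute value.

The average over the symbols vanishes if $|U|>2\lambda\nu$, because $g(y)g(y')$ is a decision tree of depth at most $2\lambda\nu$ in the symbols. We may thus assume that $w\le4\lambda\nu$.

The average over $x$ involves $w$ names, each with a nonzero coefficient: those on the support of $U$, those of $B$ in $y$, and those of $B$ in $y'$. It vanishes if one of these names is unique. The names are independent and uniform, so by Lemma~\ref{lem:repeat} the expectation in the term is at most $(4w/\nu)^{w/2}$ in absolute value.

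By Lemma~\ref{lem:count}, the whole sum is at most
\[
\sum_{2\ell\le w\le4\lambda\nu}\bigl(2K(w/\nu)^{1/4}\bigr)^w(w/\nu)^{w/4}\le\sum_{w\ge2\ell}2^{-w}(2\ell/\nu)^{\ell/2}\le(2\ell/\nu)^{\ell/2}.
\]
Here we used that $2K(4\lambda)^{1/4}=1/2$ and that $(w/\nu)^w$ is decreasing for $w\le\nu/3$.
\end{proof}

\subsection{Traces}

Fix a program with time at most $k\nu$. Cut its computation into $r$ \emph{blocks} of $b=\lceil k\nu/r\rceil\le2k\nu/r$ steps. A computation that has reached a sink stays there and makes no more probes.

\begin{definition}
The \emph{trace} of an input consists of the nodes $N_0,\dots,N_r$ visited at the block boundaries, together with the number $n_{j,c}$ of probes in block $j$ that touch copy $c$, for all $j\in[r]$ and $c\in[L]$. Copy $c$ is \emph{heavy} for the trace if $\sum_jn_{j,c}>kh/\lambda$, and \emph{light} otherwise.
\end{definition}

Fix a trace that occurs for some input. For an arbitrary input $y$, the \emph{run of block $j$} starts at $N_{j-1}$ and follows the program on $y$ for $b$ steps. Let $f_j(y)$ be $1$ if this run ends at $N_j$ and produces the counts $n_{j,1},\dots,n_{j,L}$, and $0$ otherwise. The indicator that $y$ has the given trace is then
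\[
f=f_1\cdots f_r.
\]

\section{Technical overview of our analysis}\label{sec:overview}

This section is informal and is not used in the proofs.

\subsection{Randomizing one copy}

Without masks, a program could evaluate a parity check $Z$ of $\mu$ in one scan. With masks, it also has to predict the corresponding sum of masks. Replacing one planted copy by a random one changes the probability of a trace by a sum of at most $2^{ah}$ such correlations, each involving more than $\gamma h$ words.

Suppose first that there are no slot probes. If the copy is light, most of these words are read only a few times. Hence a small constant fraction $B$ of them is read only during a small part of the computation. We view that part as a player Alice, and the rest as a player Bob. Bob may know all of $x$, but he does not look at $B$. Alice has small depth, so the masking lemma bounds the correlation by roughly $L^{-|B|/4}$. Although $|B|/h$ is tiny, it does not depend on $L$. A large $L$ therefore pays for the sum over all $Z$.

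A heavy copy may be read by every block, and then this argument fails. Which copies are heavy depends on the input. However, there are only $L$ copies, so the counts fit into the trace at a cost of $O(\log\nu)$ bits. For each trace we randomize its light copies. The heavy ones are too few for any test to detect.

\subsection{Adjacency queries}

With slot probes, Bob does constrain $y_B$: the words of $B$ must avoid the slots he has inspected. If he knows $x$, he can inspect all slots whose masks differ from some fixed value. The masks on $B$ are then determined, and the cancellation is lost. So we cannot treat Bob as an arbitrary player.

We use the fact that his set of inspected slots is a \emph{union} of sets produced by short runs. Avoiding this union is a negated OR of $r$ conditions. It is approximated by a polynomial of degree much smaller than $r$, and each monomial involves so few blocks that Alice can simulate them. Different words of $B$ will pick different monomials, but a constant fraction of them pick the same one. We apply the masking lemma to those words. The losses again do not depend on $L$, which is chosen last.

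\section{Proof of main theorem (Theorem~\ref{thm:hmp})}\label{sec:main}

The following lemma is proved in Section~\ref{sec:key}.

\begin{lemma}\label{lem:key}
There are integers $r$ and $L$, depending only on $a,d,\gamma,k$, such that the following holds for all large $h$. If $f$ is the indicator of a trace, $c$ is light for that trace, and $I\subseteq[L]\setminus\{c\}$, then
\[
|P_{I\cup\{c\}}(f)-P_I(f)|\le2^{-h}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hmp}]
Take $r$ and $L$ from Lemma~\ref{lem:key}, and let $\delta=\gamma/(3rL)$. Fix a trace with indicator $f$, and let $I^*$ be its set of heavy copies. There are at most $k\nu$ probes in all, so $|I^*|h\le\lambda\nu$. Remove the light copies from $[L]$ one at a time using Lemma~\ref{lem:key}, and then apply Lemma~\ref{lem:few} to $I^*$. This gives
\[
|P_{[L]}(f)-P_\emptyset(f)|\le L2^{-h}+2^{-\gamma h}\le(L+1)2^{-\gamma\nu/L}.
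\]
There are at most $2^{\delta\nu r}(b+1)^{rL}$ traces, and the trace determines the output. Summing over the accepting traces, the two acceptance probabilities differ by at most
\[
(L+1)(b+1)^{rL}\,2^{-2\gamma\nu/(3L)}.
\]
For large $\nu$ this is at most $2^{-\delta\nu}$.
\end{proof}

\section{Proof of main technical lemma (Lemma~\ref{lem:key})}\label{sec:key}

\paragraph{Choice of parameters.}
First set
\[
t=\Bigl\lceil\frac{2k}{\lambda\gamma}\Bigr\rceil,\qquad
R=\Bigl\lceil\frac{4kt}{\lambda}\Bigr\rceil,\qquad
\beta=\gamma2^{-R-1},\qquad
\xi=2^{-(R+a+1)/\beta}.
\]
Next choose a multiple $r$ of $R$ so large that $r_0=\lfloor\lambda r/(4k)\rfloor$ is positive and $r/r_0^2\le\xi^2/4$. Let $Q$ be the polynomial of Lemma~\ref{lem:or}, and put $\Gamma=\sum_J|Q_J|\ge1$. Finally choose $L\ge d/\lambda$ so large that
\begin{equation}\label{eq:L}
\Gamma\,(2d/L)^{2^{-r-3}}\le\xi/2.
\end{equation}
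Note that $h=d\nu/L\le\lambda\nu$.

\subsection{Isolating a set of rarely touched words}

By~\eqref{eq:density},
\begin{equation}\label{eq:diff}
P_{I\cup\{c\}}(f)-P_I(f)=\sum_{Z\ne0\text{ supported in copy }c}\widehat\mu(Z)\,\E[fD_I\chi_Z].
\end{equation}
There are at most $2^{ah}$ terms, and by~\eqref{eq:mu} only those with $|Z|>\gamma h$ contribute. Fix such a $Z$, and let $A$ be its support.

Divide the blocks into $R$ \emph{groups} of $r/R$ blocks each. A \emph{pattern} is a tuple $(A_1,\dots,A_R)$ of subsets of $A$. Given a pattern, let $F_i(y)$ indicate that $f_j(y)=1$ for every block $j$ in group $i$, and that the words of $A$ touched by the runs of these blocks are exactly those in $A_i$. Then $f$ is the sum of $F_1\cdots F_R$ over at most $2^{Rh}$ patterns. We will prove, for every pattern, that
\begin{equation}\label{eq:goal}
\bigl|\E[F_1\cdots F_R\,D_I\chi_Z]\bigr|\le\xi^{\beta h}=2^{-(R+a+1)h}.
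\end{equation}
Summing~\eqref{eq:goal} over the patterns and over $Z$ in~\eqref{eq:diff} proves the lemma.

We may assume that $F_1\cdots F_R$ is not identically zero. Since $c$ is light, this implies $\sum_i|A_i|\le kh/\lambda$. At most $kh/(\lambda t)\le\gamma h/2$ words lie in more than $t$ of the sets $A_i$. Classify the other words $e\in A$, of which there are at least $\gamma h/2$, by the set $\{i:e\in A_i\}$. The largest class gives sets $\tau\subseteq[R]$ and $B\subseteq A$ with
\[
|\tau|\le t,\qquad\ell:=|B|\ge\beta h,\qquad B\cap A_i=\emptyset\ \text{ for }i\notin\tau.
\]
Let $g=\prod_{i\in\tau}F_i$. Its depth is at most
\begin{equation}\label{eq:depth}
t\cdot\frac rR\cdot b\le\frac{2kt\nu}{R}\le\frac{\lambda\nu}2.
\end{equation}

\subsection{The contribution of the other blocks}

Call a block \emph{outer} if its group is not in $\tau$. We now describe exactly how the outer blocks depend on $y_B$.

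The \emph{erased run} of an outer block $j$ is defined like its run, with two changes. A word probe to a word of $B$ aborts the run, and a slot probe $p$ is answered with $\min\{e\notin B:p_e=p\}$. The erased run depends only on $y_{-B}$. For $e\in B$, let $W_{j,e}$ be the set of slots that the erased run probes with an answer greater than $e$, including the answer $\infty$. For a block that is not outer, put $W_{j,e}=\emptyset$.

\begin{lemma}\label{lem:erase}
There is a function $G(y_{-B})\in\{0,1\}$ such that
\[
\prod_{i\notin\tau}F_i(y)=G(y_{-B})\prod_{e\in B}\one\bigl[p_e\notin W_{1,e}\cup\dots\cup W_{r,e}\bigr].
\]
\end{lemma}
\begin{proof}
Compare the real and erased runs of an outer block $j$. As long as they have agreed, their next probe is the same. If it is a word probe, the real run touches $B$ exactly when the erased run aborts, and otherwise the answers agree. If it is a slot probe $p$ with erased answer $e^\circ$, then the real answer is the smaller of $e^\circ$ and $\min\{e\in B:p_e=p\}$. So the real probe touches $B$ exactly when $p=p_e$ for some $e\in B$ with $e<e^\circ$, and otherwise the answers agree.

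Hence the real run touches no word of $B$ if and only if the erased run does not abort and $p_e\notin W_{j,e}$ for all $e\in B$. In that case the two runs coincide.

For $i\notin\tau$, the equality $F_i=1$ forces the runs in group $i$ to touch no word of $B$. We may therefore let $G$ indicate that no erased run aborts and that the erased runs meet the conditions defining $F_i$ for all $i\notin\tau$.
\end{proof}

For $e\in B$ define $\omega^e\in\{0,1\}^r$ by $\omega^e_j=\one[p_e\in W_{j,e}]$. This vector depends only on $y_{-B}$ and $p_e$. Write $Z_B$ for the restriction of $Z$ to $B$. The functions $G$, $D_I$ and $\chi_{Z-Z_B}$ do not depend on $y_B$. By Lemma~\ref{lem:erase}, the left side of~\eqref{eq:goal} is thus at most
\begin{equation}\label{eq:reduced}
\E_{x,y_{-B}}\Bigl[D_I\,\Bigl|\E_{y_B}\Bigl[g\,\chi_{Z_B}\prod_{e\in B}\one[\omega^e=0]\Bigr]\Bigr|\Bigr].
\end{equation}

\subsection{Reducing the depth}

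Write $\one[\omega^e=0]=Q(\omega^e)+\rho_e$. By Lemma~\ref{lem:or} and the choice of $r$,
\[
|Q(\omega^e)|\le1,\qquad|\rho_e|\le\xi^2/4.
\]
Expand the product over $B$ in~\eqref{eq:reduced} into $2^\ell$ products, in which each word contributes either $Q(\omega^e)$ or $\rho_e$. Apply the triangle inequality. We show that each product contributes at most $(\xi/2)^\ell$.

\paragraph{Case 1: at least $\ell/2$ words contribute $\rho_e$.}
The product is pointwise at most $(\xi^2/4)^{\ell/2}=(\xi/2)^\ell$ in absolute value. The claim follows since $\E D_I=1$.

\paragraph{Case 2: more than $\ell/2$ words contribute $Q(\omega^e)$.}
Expand each such factor as $\sum_JQ_J\prod_{j\in J}\omega_j^e$. The absolute values of the resulting coefficients sum to at most $\Gamma^\ell$. Fix one resulting term. It assigns a subset of $[r]$ of size at most $r_0$ to each of more than $\ell/2$ words. So some single set $J$ is assigned to all words of a set $B'\subseteq B$ with
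\[
\ell':=|B'|\ge\ell/2^{r+1}.
\]

Move the expectation over $y_{B\setminus B'}$ outside the absolute value. The factor contributed by a word $e\in B\setminus B'$ is either $\rho_e$ or a monomial in $\omega^e$. It is bounded by $1$ and does not depend on $y_{B'}$, and the same is true of $\chi_{Z_{B\setminus B'}}$. Dropping these factors, we see that the term, without its coefficient, contributes at most
\[
\E_{x,y_{-B'}}\Bigl[D_I\,\bigl|\E_{y_{B'}}[g'\chi_{Z_{B'}}]\bigr|\Bigr],
\qquad\text{where}\quad g'=g\prod_{e\in B'}\prod_{j\in J}\omega^e_j.
\]

Once the slots are fixed, the erased runs of the outer blocks in $J$ determine $\omega_j^e$ for all $j\in J$ and all $e\in B'$ at once. These runs look at no more than $r_0b\le\lambda\nu/2$ symbols. Together with~\eqref{eq:depth}, this shows that $g'$ has depth at most $\lambda\nu$. Moreover, $B'$ lies in copy $c\notin I$, and $1\le\ell'\le h\le\lambda\nu$. Lemma~\ref{lem:mask} therefore bounds the last expectation by
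\[
(2\ell'/\nu)^{\ell'/4}\le(2d/L)^{\ell/2^{r+3}}.
\]
Multiplying by $\Gamma^\ell$ and using~\eqref{eq:L} gives at most $(\xi/2)^\ell$, as claimed.

\medskip
Adding up the $2^\ell$ products, we find that~\eqref{eq:reduced} is at most $\xi^\ell\le\xi^{\beta h}$. This proves~\eqref{eq:goal}, and with it Lemma~\ref{lem:key}.\qed

\appendix

\section{Proof of Lemma~\ref{lem:code}}\label{app:code}

Let $N=h/d$ and $\gamma=(24\cdot2^dd^3)^{-2}$. Fill an array of $2h$ rows and $d$ columns with independent uniform elements of $[N]$. Call a nonempty set of rows \emph{bad} if each of its rows has at least three entries that are not unique within the subarray formed by the set. By Lemma~\ref{lem:repeat}, a bad set of at most $\gamma h$ rows exists with probability at most
\[
\sum_{1\le w\le\gamma h}\Bigl(\frac{6h}w\Bigr)^w2^{dw}\Bigl(\frac{dw}N\Bigr)^{3w/2}
\le\sum_{w\ge1}\bigl(6\cdot2^dd^3\sqrt\gamma\bigr)^w=\frac13.
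\]

The value of a given entry occurs at most $2d^2$ further times in expectation. By Markov's inequality, a given row contains a value occurring more than $8d^3$ times with probability at most $d\cdot2d^2/(8d^3)=1/4$. So with probability at least $1/2$ there are $h$ rows containing no such value. Fix an array that has $h$ such rows and no bad set of size at most $\gamma h$. Let $H$ consist of these $h$ rows.

Let $W$ be a nonempty set of at most $\gamma h$ rows. There are a row $e\in W$ and two columns $i_1\ne i_2$ such that all entries of $e$ outside these columns are unique within $W$. Fix all the randomness except $\theta_e$, $\theta'_e$ and the elements $u_{H(e,i)}$ for $i\notin\{i_1,i_2\}$. These $d$ field elements affect no other row of $W$.

They also determine $z_e$ bijectively. Indeed, $(\theta_e,\theta'_e)\mapsto(z_{e,i_1},z_{e,i_2})$ is a bijection because $\zeta_{i_1}\ne\zeta_{i_2}$, and each other coordinate has its own free element of $u$. So $z_e$ is uniform and independent of the other rows of $W$. Induction on $|W|$ completes the proof.\qed

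\section{Proof of Lemma~\ref{lem:red}}\label{app:red}

The notation in this appendix is independent of Sections~\ref{sec:setup}--\ref{sec:key}. Write the constraint of an edge $(v,w)$ on a labeling $\phi$ as $\phi(w)=\Pi\phi(v)+\sigma$, where $\Pi:\F_2^{a_1}\to\F_2^{a_2}$ is linear.

\subsection{Linear equations and clauses}

Let $j\in\{3,4\}$. For each left vertex $v$ introduce Boolean variables $f_{v,0}(\alpha,b)$ and $f_{v,1}(\alpha),\dots,f_{v,j-2}(\alpha)$, where $\alpha\in\F_2^{a_1}$ and $b\in\F_2$. For each right vertex $w$ introduce variables $g_w(\beta)$, where $\beta\in\F_2^{a_2}$. For each edge, all $\alpha_1,\dots,\alpha_{j-2},\beta$, and both $\rho\in\F_2$, include the equation
\[
f_{v,0}\Bigl(\Pi^{\mathsf T}\beta+\sum_{i=1}^{j-2}\alpha_i,\ \rho+\ip\beta\sigma\Bigr)+\sum_{i=1}^{j-2}f_{v,i}(\alpha_i)+g_w(\beta)=\rho.
\]
Each equation has $j$ distinct variables. Its right side is known from its position in the list, and exactly half of the right sides are $0$. Every edge produces the same constant number of equations, which depend only on that edge. The equations containing a variable come from the edges at a single vertex. So the reduction is local and the degree is bounded.

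If $\phi$ satisfies all edges, then all equations are satisfied by
\[
f_{v,0}(\alpha,b)=\ip\alpha{\phi(v)}+b,\qquad f_{v,i}(\alpha)=\ip\alpha{\phi(v)},\qquad g_w(\beta)=\ip\beta{\phi(w)}.
\]

Conversely, take any assignment. Put $F_{v,i}=(-1)^{f_{v,i}}$ for $i\ge1$, $G_w=(-1)^{g_w}$, and $F_{v,0}(\alpha)=\E_b(-1)^{f_{v,0}(\alpha,b)+b}$. Among the equations of one edge, the satisfied fraction minus the violated fraction is
\begin{align*}
\E\Bigl[F_{v,0}\Bigl(\Pi^{\mathsf T}\beta+\sum_i\alpha_i\Bigr)\prod_{i\ge1}F_{v,i}(\alpha_i)\cdot G_w(\beta)(-1)^{\ip\beta\sigma}\Bigr]
&=\sum_u\widehat G_w(\Pi u+\sigma)\prod_{i=0}^{j-2}\widehat F_{v,i}(u)\\
&\le\Bigl(\sum_u\widehat F_{v,1}(u)^2\,\widehat G_w(\Pi u+\sigma)^2\Bigr)^{1/2}.
\end{align*}
The inequality uses Cauchy--Schwarz, the bound $\sum_u\widehat F_{v,0}(u)^2\le1$, and, when $j=4$, the bound $|\widehat F_{v,2}|\le1$.

Label the vertices independently, using the distribution $\widehat F_{v,1}^{\,2}$ at $v$ and $\widehat G_w^{\,2}$ at $w$. The last sum is the probability that this labeling satisfies the edge. If the Label Cover value is at most $\eps$, concavity of the square root shows that at most a $(1+\sqrt\eps)/2$ fraction of the equations hold.

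Taking $j=3$ proves the claim for MAX-3LIN. For MAX-3SAT, replace each equation by the four clauses that exclude its violating assignments. All four hold when the equation does, and exactly three hold otherwise. This gives the bound $(7+\sqrt\eps)/8$.

\subsection{Cuts}

Take $j=4$, and let $M$ be the number of equations. Make a vertex for each variable. For an equation $X_1+X_2+X_3+X_4=\rho$, use the set $\Omega_\rho$, where
\[
\Omega_0=\{1000,0100,0010,0001\},\qquad\Omega_1=\{0000,1100,1010,1001\}.
\]
The set $\Omega_\rho$ contains one vector from each complementary pair of vectors of parity $\rho+1$. For each $\omega\in\Omega_\rho$ add a new vertex $Y_\omega$. Join it to $X_i$ by an edge if $\omega_i=0$, and by a path of length two through a new vertex if $\omega_i=1$.

The graph is simple and has bounded degree. The shape of each gadget is known from the position of its equation, so the vertices and edges can be numbered in advance. Hence the reduction is local.

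Fix the sides $X\in\F_2^4$ of the four variables. With any middle vertex placed optimally, the connection from $Y_\omega$ to $X_i$ has $\omega_i+1$ cut edges if $Y_\omega\ne X_i+\omega_i$, and $\omega_i$ cut edges otherwise. The best contribution of the gadget is therefore
\[
\sum_{\omega\in\Omega_\rho}\Bigl(|\omega|+\max\{|X+\omega|,\,4-|X+\omega|\}\Bigr),
\]
where $|\cdot|$ is the Hamming weight. If the equation holds, every $X+\omega$ has odd weight, and the maxima sum to $12$. If it fails, one maximum is $4$ and the other three are $2$, so they sum to $10$. Finally, $\sum_\omega|\omega|$ is $4$ for $\rho=0$ and $6$ for $\rho=1$, and these cases occur equally often.

So the MAX-CUT value is $17M-2V$, where $V$ is the least number of equations violated by an assignment. We have $V=0$ when the Label Cover value is $1$, and $V\ge(1-\sqrt\eps)M/2$ when it is at most $\eps$.\qed

\end{document}
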